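\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\tn}{[\psi]_2}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf The cone of special Lagrangian classes\\ on Calabi--Yau threefolds}
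\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, asymptotically, which homology classes of a simply connected Calabi--Yau threefold contain a special Lagrangian submanifold. It is necessary that the least mass of a real cycle in the class be equal to the modulus of its period. This condition defines a closed cone, and we prove that all large integral classes in its interior contain smooth, connected, embedded special Lagrangians. Moreover, every calibrated real cycle, however singular, is a limit of multiples of such submanifolds. Both results rest on the fact that calibrated cycles can be smoothed without loss of positivity, which is false on K3 surfaces. It follows that every integral class is a sum of two classes of embedded special Lagrangians.
\end{abstract}

\noindent{\small\emph{2020 Mathematics Subject Classification}: 53C38, 53D12, 32Q25, 49Q15.\\
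\emph{Keywords}: special Lagrangian submanifolds, calibrated currents, Calabi--Yau threefolds.}

\section{Introduction}

A special Lagrangian submanifold of a Calabi--Yau manifold is calibrated by the real part of a holomorphic volume form \cite{HL82}. Its volume is therefore the modulus of its period, and no homologous cycle is smaller. One would like to know which homology classes contain such a submanifold.

On a K3 surface, hyperk\"ahler rotation turns this into a question about holomorphic curves. In this way Lai, Lin and Schaffler \cite{LLS20} represent each Lagrangian class of square at least $-2$ by special Lagrangians of a common phase. For a dense set of K\"ahler classes, including the rational ones, they deduce that every Lagrangian class is a sum of special Lagrangian classes. Such a decomposition is the homological trace of the Harder--Narasimhan property expected from the conjectures of Thomas--Yau \cite{TY02} and Joyce \cite{Joy15}.

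In dimension three there is no rotation. The constructions in the literature use a real structure \cite{Bry99}, a degeneration \cite{HS17,Li22,CL24}, or special Lagrangians that are already given \cite{Lee03,Joy03}. Minimizing volume among Lagrangians \cite{SW01} can produce cycles that are not special \cite{Wol05}; see \cite{Din26} for the present state of this approach. None of these methods gives a criterion for a prescribed class.

There is one evident obstruction. Let $(X,\omega,\Omega)$ be a compact simply connected Calabi--Yau threefold, with the Ricci-flat metric of any K\"ahler class. For $\gamma\in H_3(X,\bR)$ put $Z(\gamma)=\int_\gamma\Omega$, and let $\|\gamma\|$ be the least mass of a closed real current in $\gamma$. Equivalently, $\|\gamma\|$ is the supremum of $\int_\gamma\beta$ over closed forms $\beta$ of comass at most one \cite{Fed74}. Every special Lagrangian class lies in the closed cone
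\[
\cC_X=\{\gamma\in H_3(X,\bR):\|\gamma\|=|Z(\gamma)|\}.
\]
We prove that asymptotically there is no other obstruction. Write $\cC_X^\circ$ for the set of nonzero interior points of $\cC_X$.

\begin{thm}[$\subseteq$ Theorem~\ref{thm:cone}]\label{thm:A}
The cone $\cC_X$ is nonzero and is the closure of $\cC_X^\circ$. In any closed cone contained in $\cC_X^\circ\cup\{0\}$, all but finitely many classes of $H_3(X,\bZ)$ are represented by smooth, connected, embedded special Lagrangian submanifolds.
\end{thm}

The condition $\gamma\in\cC_X$ only provides a calibrated current with real coefficients. It may be diffuse, or singular, or concentrated on a rigid special Lagrangian sphere. All such currents come from smooth submanifolds.

\begin{thm}[= Theorem~\ref{thm:approx}]\label{thm:B}
Every closed real current calibrated by $\re\Omega$ is a weak limit of positive multiples of connected embedded special Lagrangians whose phases tend to zero.
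\end{thm}

This is the special Lagrangian form of the Hodge conjecture for positive currents. For complex subvarieties of a projective manifold, the corresponding statement holds in codimension one by Demailly \cite{Dem82} and fails in codimension two by Babaee--Huh \cite{BH17}.

What makes both theorems sharp is a regularization result. A closed positive $(1,1)$-current can be smoothed only with a loss of positivity, which is governed by its Lelong numbers \cite{Dem92}. This is why the effective cone of a K3 surface can be larger than its nef cone. In our setting there is no loss.

\begin{thm}[$\subseteq$ Theorem~\ref{thm:reg}]
Every closed real current calibrated by $\re\Omega$ is a weak limit of smooth closed currents which lie at each point in the interior of the cone of special Lagrangian planes.
\end{thm}

The reason is a gap between two exponents. Smoothing by the heat flow makes an error whose kernel has order $4$. On the other hand, closed positive currents of bounded mass can be focused along any calibrated current with a kernel of any order less than $9/2$. The gap comes from the inequality for trace-free matrices that Stein and Weiss used for harmonic gradients \cite{StW60}.

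Theorem~\ref{thm:A} also settles the decomposition problem of \cite{LLS20} for threefolds, over $\bZ$ and for every K\"ahler class.

\begin{cor}[= Corollary~\ref{cor:decomp}]
Every class in $H_3(X,\bZ)$ is a sum of two classes of connected embedded special Lagrangians. If $X$ is rigid, then all but finitely many classes contain a connected embedded special Lagrangian.
\end{cor}

Our bounds are not effective, and we do not decide the case of classes on the boundary of $\cC_X$. We do not claim that the submanifolds are unobstructed in the sense of Floer theory.

The sections follow the order of the proof. Section~\ref{sect:reg} contains the regularization. Section~\ref{sect:near} approximates a smooth positive current by immersed Lagrangians of small phase. It combines Sullivan's use of the Hahn--Banach theorem \cite{Sul76} with local flexibility in the sense of Gromov \cite{Gro86}, and it is related to the surfaces with prescribed Gauss image of Burago--Ivanov \cite{BI04}. Section~\ref{sect:glue} removes the phase with a large number of Lawlor necks. The necks act as point sources, as in Joyce's balancing condition \cite{Joy03} and in the doubling constructions of Kapouleas \cite{Kap17}. The main results are deduced in Section~\ref{sect:main}.

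\section{Calibrated currents on Calabi--Yau threefolds}\label{sect:reg}

After fixing notation, we prove a pointwise inequality in $\bC^3$. Integrating it against a calibrated current gives the regularization theorem.

\subsection{Calibrated and ample currents}

We identify an oriented $3$-plane $P$ with its unit $3$-vector, and normalize $\Omega$ so that $\Omega(P)=e^{i\theta(P)}$ when $P$ is Lagrangian. The number $\theta(P)$ is the \emph{phase}, and $P$ is \emph{special} if its phase is zero. A \emph{special Lagrangian} is a compact oriented Lagrangian of constant phase.

A $3$-vector is \emph{primitive} if its contraction with $\omega$ vanishes. Any nonempty open set of Lagrangian planes in $T_xX$ spans the primitive $3$-vectors. The special planes span the subspace $E_x$ on which $\im\Omega$ vanishes, and they generate a closed convex cone $K_x\subset E_x$. We write $\xi\ge\xi'$ if $\xi-\xi'\in K_x$. The $\SU(3)$-average $T_0$ of the special planes is an interior point of $K_x$. The space $E_x$ is the sum of $\bR T_0$ and the real primitive $3$-vectors of type $(2,1)+(1,2)$, which form the irreducible representation $\mathrm{Sym}^2\bC^3$.

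Currents have dimension three and real coefficients. A $3$-vector field $\xi$ is regarded as the current $\alpha\mapsto\int_X\alpha(\xi)\,\vol_X$. The parallel field $T_0$ is closed. A measure $\mu$ on the bundle of oriented Lagrangian planes defines the current $T_\mu(\alpha)=\int\alpha(P)\,d\mu$.

A closed current $T$ is \emph{calibrated} if its mass is $T(\re\Omega)$. Equivalently, $T=T_\mu$ for a finite positive measure $\mu$ on the special planes. We call $T$ \emph{ample} if it is a smooth closed section of the interior of $K$. Every real class has a representative of least mass. Hence $\cC_X$ consists of the classes of currents that are calibrated for one of the forms $e^{-i\vartheta}\Omega$.

\subsection{An inequality in flat space}

Since $\re\Omega$ attains its maximum on the special planes, every vector field $W$ on $\bC^3$ satisfies
\begin{equation}\label{eq:div}
d(\iota_W\re\Omega)(P)=\operatorname{div}_PW\qquad\text{for special }P.
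\end{equation}
For a symmetric endomorphism $B$ of $\bR^6$, let $\beta_B$ be the Lie derivative of $\re\Omega$ along $v\mapsto Bv$. Then $\beta_B(P)=\tr_PB$ for special $P$. Every linear form on $E$ is given by a unique $B=b+q$, where $b\in\bR$ and $q(z)=Q\bar z$ with $Q$ complex symmetric. We have $\beta_B(T_0)=3b$. Let $\cB$ be the set of those $B=1+q$ for which $\beta_B\ge0$ on $K$. It is compact, and $\xi\in E$ lies in $K$ if and only if $\beta_B(\xi)\ge0$ for all $B\in\cB$.

For a symmetric endomorphism $H$, acting on $3$-vectors as a derivation, put
\[
S(H)=(\tr H)\,T_0-H\cdot T_0.
\]
The complex linear part of $H$ multiplies $T_0$ by $\frac12\tr H$. The antilinear part $h$ sends $T_0$ to the summand $\mathrm{Sym}^2\bC^3$. Thus $S(H)\in E$. The invariant form $(h,q)\mapsto\beta_q(h\cdot T_0)$ is symmetric, because $[h,q]\in\mathfrak u(3)$. Evaluating it on $z\mapsto(\bar z_1,0,0)$ shows that it equals $\frac12\tr(hq)$. Therefore
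\begin{equation}\label{eq:S}
\beta_B(S(H))=\tfrac12\bigl(3\tr H-\tr(qH)\bigr)\qquad\text{for }B=1+q.
\end{equation}

Fix $m=17/4$. For $\rho>0$ and $v\in\bC^3$ define
\[
\jv=(|v|^2+\rho^2)^{1/2},\qquad G=-\frac{2\jv^{2-m}}{m-2},\qquad
\alpha_B=\jv^{-m}\bigl(\iota_{Bv}\re\Omega-\iota_v\beta_B\bigr).
\]

\begin{lemma}\label{lem:flat}
There is a constant $C$ such that, for all $\rho$, $v$, $B\in\cB$ and special $P$,
\[
\beta_B(S(\nabla^2G))+d\alpha_B(P)+C\jv^{-m}\beta_B(P)\ \ge\ \tfrac12\jv^{-m}.
\]
\end{lemma}

\begin{proof}
Put $u=v/\jv$, and let $I$ be $\jv^m$ times the sum of the first two terms. It is a continuous function of $(B,P,u)$ on a compact set, since $|u|\le1$. As $\beta_B(P)\ge0$, it suffices to prove $I\ge1$ when $\beta_B(P)=0$.

We may assume that $P=\bR^3$. Write $Q=Q_1+iQ_2$ and $u=x+iy$, so that $\tr Q_1=-3$. If $A$ is real, symmetric and trace-free, then $e^{isA}\bR^3$ is special, and
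\[
0\le\beta_B(e^{isA}\bR^3)=3+\re\tr(e^{-2isA}Q)=2s\tr(AQ_2)-2s^2\tr(A^2Q_1)+O(s^3).
\]
Hence $Q_2$ is a scalar $c$, and $\tr(A^2Q_1)\le0$. For a unit vector $n$ take $A=3n\otimes n-1$. Then $A^2=1+3n\otimes n$, and we get
\begin{equation}\label{eq:kato}
Q_1(n,n)\le1.
\end{equation}

We now compute the three contributions to $I$. Since $\nabla^2G=2\jv^{-m}(1-m\,u\otimes u)$, formula \eqref{eq:S} gives
\[
\jv^m\beta_B(S(\nabla^2G))=18-3m|u|^2+m\bigl(Q_1(x,x)-Q_1(y,y)+2c\,x\cdot y\bigr).
\]
By \eqref{eq:div} and $\tr_PB=0$,
\[
\jv^m\,d\bigl(\jv^{-m}\iota_{Bv}\re\Omega\bigr)(P)=-m\bigl(|x|^2+Q_1(x,x)+c\,x\cdot y\bigr).
\]
For any real matrix $A$, the value of $\beta_q$ on the columns of $1+iA$ is
\[
\re\bigl(\det(1+iA)\tr((1+iA)^{-1}Q(1-iA))\bigr).
\]
Its linear term is $-\tr A\tr Q_2+2\tr(Q_2A)=-c\tr A$, while $\re\Omega$ has no linear term. Taking $A=y\otimes x$ gives $(u^\flat\wedge\iota_u\beta_B)(P)=-c\,x\cdot y$. Hence
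\[
\jv^m\,d\bigl(\jv^{-m}\iota_v\beta_B\bigr)(P)=mc\,x\cdot y.
\]
The terms containing $c$ and $Q_1(x,x)$ cancel. By \eqref{eq:kato},
\[
I=18-3m|u|^2-m|x|^2-mQ_1(y,y)\ \ge\ 18-4m=1.\qedhere
\]
\end{proof}

\subsection{Regularization without loss of positivity}

\begin{thm}\label{thm:reg}
Let $T$ be calibrated. There are ample currents $T^\rho$ which converge weakly to $T$ as $\rho\to0$, and whose classes have the form $(1+o(1))[T]+o(1)[T_0]$.
\end{thm}

\begin{proof}
Write $T=T_\mu$. In this proof $c,C>0$ are independent of $\rho$. For $x,y\in X$ at distance $d$, put $\jv=(d^2+\rho^2)^{1/2}$ and
\[
k_s(x)=\int\jv^{-s}\,d\mu(y,P).
\]
Let $\chi(d)$ be a cutoff with small support. On this support, let $v=\exp_x^{-1}y$, and let $\bar P\in K_x$ be the parallel transport of $P$ from $y$. Set
\[
A(x)=\int\chi\jv^{-m}\bar P\,d\mu,\qquad f(x)=\int\chi\,G(v)\,d\mu .
\]
We will use repeatedly that any $\xi\in E_x$ satisfies $\xi\ge-C|\xi|T_0$.

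The section $S(\nabla^2f)$ of $E$ is the current $\alpha\mapsto-T_0(\mathrm{Lie}_{\nabla f}\alpha)$. It vanishes on closed forms, so it is closed and null-homologous. Fix $x$ and $B\in\cB$, and apply Lemma~\ref{lem:flat} to $(v,\bar P)$ in $T_xX$. Multiply by $\chi$ and integrate against $\mu$. The Hessian of $G(v)$ in the variable $x$ differs from its flat Hessian by $O(\jv^{2-m})$. In normal coordinates at $x$, the planes $P$ and $\bar P$ differ by $O(d)$. Thus $T(d(\chi\alpha_B))=0$ gives $\int\chi\,d\alpha_B(\bar P)\,d\mu=O(k_{m-1})$. The region where $\chi\ne1$ also contributes $O(k_{m-1})$. Since $B$ is arbitrary,
\begin{equation}\label{eq:focus}
S(\nabla^2f)+CA\ \ge\ \bigl(\tfrac16k_m-Ck_{m-1}\bigr)T_0.
\end{equation}

The field $A$ is not closed, so we replace it using the heat flow $T(\tau)=e^{-\tau\Delta}T$ of the Hodge Laplacian. The current $T(\tau)$ is smooth, closed and homologous to $T$. It takes values in $E$, because $\Delta$ commutes with parallel projections. The expansion of the heat kernel \cite[Chapter~2]{BGV92} gives, for $\tau\le1$,
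\[
T(\tau)=\int h_\tau\bar P\,d\mu+O\Bigl(\int\bigl(\tau^{-2}e^{-d^2/4\tau}+\tau\bigr)d\mu\Bigr),\qquad h_\tau\ge c\chi\tau^{-3}e^{-d^2/4\tau},
\]
where $h_\tau(x,y)$ is a scalar kernel. It follows that
\begin{equation}\label{eq:heat}
T(\rho^2)\ge-C\rho^{m-4}k_mT_0,\qquad
V:=\int_{\rho^2}^1\tau^{2-m/2}\,T(\tau)\,d\tau\ \ge\ cA-Ck_{m-2}T_0 .
\end{equation}
For every $\eta>0$ we have $k_{m-1}+k_{m-2}\le\eta k_m+C_\eta$. By \eqref{eq:focus} and \eqref{eq:heat}, there are therefore constants $C_1,C_2$ such that
\[
U_\rho:=S(\nabla^2f)+C_1V+C_2T_0\ \ge\ c(k_m+1)T_0.
\]
The current $U_\rho$ is ample. Its class is a bounded combination of $[T]$ and $[T_0]$, so its mass $U_\rho(\re\Omega)$ is bounded. As $m-4=1/4$, the current $T^\rho=T(\rho^2)+\rho^{1/8}U_\rho$ is ample for small $\rho$ and has the required properties.
\end{proof}

Rescaling $T^\rho$ and adding a positive multiple of $T_0$, we obtain the following.

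\begin{cor}\label{cor:big}
If $T$ is calibrated and $\varepsilon>0$, then $[T]+\varepsilon[T_0]$ contains an ample current.
\end{cor}

\begin{rmk}
The corollary is false on a K3 surface when $T$ is a special Lagrangian sphere. There $[T]+\varepsilon[T_0]$ has negative square for small $\varepsilon$, whereas an ample current is dual to a K\"ahler form for the rotated complex structure.
\end{rmk}

\section{Lagrangians of small phase}\label{sect:near}

Here we approximate an ample current by closed immersed Lagrangians of small phase. We first reduce their construction to a linear problem, and then solve that problem by duality.

\subsection{Sheets and cycles}

Fix $0<\delta<1$. A \emph{sheet} is an embedded oriented Lagrangian, not necessarily closed, with $|\theta|<\delta$. A \emph{$\delta$-Lagrangian} $L$ is an immersion of a closed oriented $3$-manifold, possibly disconnected, which is locally a sheet. Its Gauss map pushes its volume forward to a measure $\mu_L$ on the compact bundle $\cG$ of planes with $|\theta|\le\delta$.

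A \emph{chain} is an element $z=\sum_i(D_i,\varphi_i)$ of $\bigoplus_DC_c^\infty(D)$, where $D$ runs over all sheets. It defines a signed measure $\mu_z$ on $\cG$, and it is \emph{positive} if all $\varphi_i\ge0$. It is a \emph{cycle} if
\[
d\varphi_i=\sum_j\eta_{ij},\qquad \eta_{ij}=-\eta_{ji},
\]
for $1$-forms $\eta_{ij}$ compactly supported in a common open subset of $D_i$ and $D_j$. The current of a cycle is closed.

A \emph{modification} $D'$ of $D$ is a sheet obtained by an isotopy supported in a compact part of $D$ inside a small ball. If $\varphi=1$ near that part and $\varphi'$ is the corresponding function on $D'$, then $(D,\varphi)-(D',\varphi')$ is a null-homologous cycle.

\begin{lemma}\label{lem:bend}
If $D$ and $D'$ are sheets through $x$, then a modification of $D$, supported arbitrarily near $x$, contains a neighbourhood of $x$ in $D'$.
\end{lemma}

\begin{proof}
Suppose first that the tangent planes are close. Then $D'$ is locally the graph of $df$ over $D$, where $f$ vanishes to second order at $x$ and has small Hessian. The graph of $d(\chi(\cdot/r)f)$, for a cutoff $\chi$ and small $r$, is the required sheet. In general, join the tangent planes by a path in the connected set $\{|\theta|<\delta\}$ and repeat this finitely many times.
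\end{proof}

By a \emph{block} we mean a compact domain with corners in a sheet, or the complement of an open embedded simplex in a $\delta$-Lagrangian.

\begin{lemma}\label{lem:blocks}
Suppose that the faces of finitely many blocks are paired, so that paired faces coincide, the two sheets agree near them, and the two blocks lie on opposite sides. Then the sum of the blocks is homologous to a $\delta$-Lagrangian whose Gauss measure is arbitrarily close to theirs.
\end{lemma}

\begin{proof}
Glue the blocks. Away from the edges we get an oriented manifold which is locally a sheet. Around an edge, the blocks wind $k\ge1$ times in one sheet, so the map is $(w,s)\mapsto(w^k,s)$ in suitable coordinates. Near a vertex it is the cone over a branched covering of $S^2$ by a connected surface.

Remove small balls around the vertices, and perturb $w^k$ to have simple branching. By the L\"uroth--Clebsch theorem (see \cite{BE79}), the branch points of a connected simple covering of $S^2$ can be joined in pairs by disjoint arcs, with equal monodromy at the two ends of each arc. Pushing the arcs into the ball extends the covering over the ball. We obtain a closed manifold whose map is a local diffeomorphism to a sheet, except along a link.

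Near a component of the link, the map is the double covering $z=w^2$ of an immersed solid torus, where $(z,s)$ are Fermi coordinates for a suitable orthonormal framing of the core. Choose a Weinstein chart which is standard to first order along this solid torus. Replace the covering by the graph of
\[
\lambda\,d\bigl(\chi(|z|)\re z^{3/2}\bigr),
\]
the local model for branched deformations in \cite{He23}. Where $\chi=1$ this is the smooth immersion $(w,s)\mapsto(w^2,s;\frac32\lambda\bar w,0)$. It is special for the flat structure of the chart, since $\re z^{3/2}$ is a harmonic function of two variables. Choose the support of $\chi$ small, and then $\lambda$ small. The phase is then uniformly close to that of the solid torus, and the Gauss measure changes as little as we wish.
\end{proof}

\begin{lemma}\label{lem:poscycle}
If $z$ is a positive cycle, then $\mu_z$ is a weak limit of positive multiples of Gauss measures of $\delta$-Lagrangians.
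\end{lemma}

\begin{proof}
Take a fine triangulation of $X$ transverse to the $D_i$. Near the supports of $\varphi_i$ and $\eta_{ij}$, the components of the intersections of $D_i$ with the $6$-simplices are small blocks. We identify blocks, or faces, coming from different $D_i$ if they coincide and the sheets agree near them. Choose a point $x_Y$ in each block $Y$, and give $Y$ the weight $\sum\varphi_i(x_Y)$, summed over the $i$ for which $Y$ is a block of $D_i$.

Fix a face. For each $D_i$ having this face, join the marked points of the two adjacent blocks by a path $l_i$ inside them, which depends only on the face and the blocks. The total weights on the two sides differ by $\sum_{i,j}\int_{l_i}\eta_{ij}$. If $\eta_{ij}$ does not vanish on $l_i$, then both blocks belong to $D_j$, because the mesh is small. In that case $l_j=l_i$. So the sum is zero.

These balancing equations have integer coefficients. Hence the weights can be approximated by nonnegative rational solutions. Clear denominators, take that many copies of each block, and apply Lemma~\ref{lem:blocks}. The weighted measures tend to $\mu_z$ as the mesh tends to zero.
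\end{proof}

\begin{lemma}\label{lem:classes}
The classes of cycles span $H_3(X,\bR)$. If every point of $X$ lies on a $\delta$-Lagrangian, then the classes of $\delta$-Lagrangians generate $H_3(X,\bZ)$.
\end{lemma}

\begin{proof}
By the Hurewicz theorem, a class $\gamma\in H_3(X,\bZ)$ is represented by an immersed $S^3$. On an immersed tubular neighbourhood $W$, the form $\omega$ is exact and the tangent bundle has an $\SU(3)$-frame. So there is a smooth family of small parametrized sheets $\Phi_y\colon B^3\to W$ with $\Phi_y(0)=y\in S^3$. Lift them to Legendrians through $(y,0)$ in $W\times\bR$.

Fix a tetrahedron $\Delta\subset B^3$. The vertices of a fine barycentric subdivision of $S^3$ have four colours, which identify each simplex $\sigma$ with a face $\Delta_\sigma$. We construct Legendrian embeddings $\Phi_\sigma$, close to $\Phi_y$ for $y\in\sigma$, with $\Phi_\sigma=\Phi_\tau$ near $\Delta_\tau$ for $\tau\subset\sigma$. The neighbourhoods are fixed in advance, and they shrink rapidly as $\dim\sigma$ grows. By induction, the maps $\Phi_\tau$ patch together near $\partial\Delta_\sigma$. Up to a small reparametrization, the result is the $1$-jet graph of a small function over $\Phi_y$. Cutting off the function and the reparametrization gives $\Phi_\sigma$. All errors tend to zero with the mesh, so the $\Phi_\sigma$ project to sheets.

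The singular cycle $\sum\pm\Phi_\sigma(\Delta)$, summed over the $3$-simplices, is homotopic to the given sphere. Replacing the indicator function of $\Delta$ by a fine mollification gives a cycle in our sense, in the same real class.

For the second statement, subdivide the singular cycle. By the hypothesis and Lemma~\ref{lem:bend}, we may assume that each negative simplex lies in a $\delta$-Lagrangian $L_k$. Replace it by its complement in $L_k$. Lemma~\ref{lem:blocks} now represents $\gamma+\sum[L_k]$ by a $\delta$-Lagrangian.
\end{proof}

\subsection{Duality}

A measure on $\cG$ is \emph{admissible} if it has the form $\mu=\mu_x\vol_X$, for a weakly continuous family of positive measures $\mu_x$ on $\{|\theta|\le\delta/2\}$, and $T_\mu$ is smooth and closed. Two examples are the invariant measure $\mu^0$ on the special planes and the uniform measure $\mu^\delta$ on $\{|\theta|\le\delta/2\}$. We normalize both to have current $T_0$.

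By \emph{averaging} we mean integrating over a finite-dimensional family $\{\phi_s\}$ of Hamiltonian diffeomorphisms close to the identity, against a smooth compactly supported probability measure. We require $s\mapsto\phi_s(x)$ to be a submersion for every $x$. Averaging turns weak convergence of positive measures into uniform weak convergence of the $\mu_x$, and into $C^\infty$ convergence of the currents.

\begin{lemma}\label{lem:null}
Let $k\in C(\cG)$. Let $\ell$ be a linear functional on chains which vanishes on cycles and satisfies $\ell(z)\le\mu_z(k)$ for positive $z$. Then $\mu(k)\ge0$ for every admissible $\mu$. If $k=0$, then $\ell=0$.
\end{lemma}

\begin{proof}
For large $C$, the functional $\nu=C\re\Omega-\ell$ is nonnegative on positive chains. It defines Radon measures $\nu_D$ on sheets. They are compatible with restriction, and modifications preserve their mass. Suppose that $D'$ is the graph of $df$ over a ball $O\subset D$, that $O'\Subset O$, and that $f$ is small enough in $C^2$. Cutting off $f$ between $O'$ and $\partial O$ gives
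\begin{equation}\label{eq:compare}
\nu_{D'}(O')\le\nu_D(O),\qquad \nu_D(O')\le\nu_{D'}(O).
\end{equation}
Thus $\ell$ is continuous on smooth families of chains.

In a Darboux chart, let $\ell^\varepsilon$ be the average of the translates of $\ell$ against a mollifier. It is defined on any compact set of planes with $|\theta|<\delta$, once $\varepsilon$ is small. On affine planes it has a density $F(x,P)$, which is continuous, and smooth in $x$. Apply \eqref{eq:compare} to a sheet and its tangent plane, on shrinking concentric balls whose radii have ratio close to one. This shows that $\ell^\varepsilon$ has density $F(x,T_xD)$ on every sheet $D$.

Fix $x$ and write this integrand, in graph coordinates, as a function of a symmetric matrix $A$. Rescaling modifications at $x$ gives
\[
\int\bigl(F(A+\nabla^2v)-F(A)\bigr)=0
\]
for all small compactly supported $v$. Hence $\partial_{\xi\otimes\xi}^2F=0$ as a distribution, for all $\xi\in\bR^3$. This system is of finite type, so $F$ is a polynomial and the identity holds for all $v$. Such a null Lagrangian is an affine combination of the minors of $A$ \cite{BCO81}. In other words, $\ell^\varepsilon$ is integration of a unique smooth primitive $3$-form $\alpha^\varepsilon$.

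Write $d\alpha^\varepsilon=\omega\wedge\eta^\varepsilon$. The variation of $\int_D\alpha^\varepsilon$ under a compactly supported Hamiltonian $f$ is $\pm\int_Df\,d\eta^\varepsilon$, and it vanishes. So the primitive form $d\eta^\varepsilon$ vanishes on an open set of Lagrangian planes, and $d\eta^\varepsilon=0$.

For constant $P$, the function $\alpha^\varepsilon(P)$ is the mollification of a fixed measure, obtained by integrating $\ell$ over the translates of $P$. Therefore $\alpha^\varepsilon$ converges to a form $\alpha$ with measure coefficients. Whenever a smooth family $z_s$ has a smooth average current $T$, continuity gives $T(\alpha)=\int\ell(z_s)\,ds$. This shows that $\alpha$ does not depend on the chart.

Globally, $d\alpha=\omega\wedge\eta$ with $d\eta=0$. By the hard Lefschetz theorem $\eta=d\xi$, so $\alpha-\omega\wedge\xi$ is closed. It vanishes on averages of cycles, so it is exact by Lemma~\ref{lem:classes}. Hence $T(\alpha)=0$ for every smooth closed primitive $T$.

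We have $\alpha^\varepsilon(P)\le k(P)+o(1)$, locally uniformly. Integrating with a partition of unity gives $0=T_\mu(\alpha)\le\mu(k)$. If $k=0$, then $\alpha^\varepsilon\le0$ on the support of $\mu^\delta$, so $|\alpha^\varepsilon|\le-C\alpha^\varepsilon(T_0)$. Then $T_0(\alpha)=0$ forces $\alpha=0$, and so $\ell=0$.
\end{proof}

\begin{prop}\label{prop:dense}
Every admissible measure is a weak limit of positive multiples of Gauss measures of $\delta$-Lagrangians. The classes of $\delta$-Lagrangians generate $H_3(X,\bZ)$.
\end{prop}

\begin{proof}
Take a sheet $D$ through a point $x$, and $\varphi\ge0$ equal to $1$ near $x$. By a small translation and Lemma~\ref{lem:bend}, any germ of a sheet near $x$ lies in a modification of $D$. Summing finitely many $(D,\varphi)$ gives a positive chain $U$ with this property: for every chain $z$, some $nU+z$ is positive modulo cycles.

Suppose that the first statement fails for $\mu$. By Lemma~\ref{lem:poscycle} and the Hahn--Banach theorem, some $k\in C(\cG)$ has $\mu(k)<0$ and $\mu_z(k)\ge0$ for all positive cycles $z$. Consider the convex cone
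\[
\{([z],s):z\text{ positive},\ s\ge\mu_z(k)\}\ \subset\ (\text{chains}/\text{cycles})\oplus\bR .
\]
It omits $(0,-1)$, and $([U],\mu_U(k)+1)$ is an algebraic interior point. So a nonzero functional $\lambda s-\ell(z)$ is nonnegative on it, with $\lambda\ge0$. Lemma~\ref{lem:null}, applied to $\lambda k$, gives first $\lambda=0$ and then $\ell=0$. This is a contradiction.

Apply the first statement to $\mu^0$, with $\delta/2$ in place of $\delta$. After a small Hamiltonian isotopy, we get a $\delta$-Lagrangian through any given point. Lemma~\ref{lem:classes} gives the second statement.
\end{proof}

\subsection{Prescribing the homology class}

Let $T$ be ample. For small $c>0$, the field $T-cT_0$ is locally a positive combination of finitely many continuous fields of special planes. A partition of unity gives an admissible measure $\mu^T\ge c\mu^0$ on the special planes whose current is $T$. Fix also $\gamma_j\in H_3(X,\bZ)$ and $N_j\to\infty$ with $\gamma_j/N_j\to[T]$.

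\begin{prop}\label{prop:seed}
For every $\varepsilon>0$ and all large $j$, there are $\varepsilon$-Lagrangians $L_j$ in the classes $\gamma_j$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Their second fundamental forms, with all derivatives, are bounded independently of $j$.
\item $\mu_{L_j}/N_j\to\mu=\mu_x\vol_X$, where $\mu_x$ is continuous in $x$ and within $\varepsilon$ of $\mu^T_x$ in the bounded Lipschitz distance.
\item $T_\mu$ is smooth, within $\varepsilon$ of $T$ in $C^{10}$, and satisfies $\im\Omega(T_\mu)=0$ at every point.
\end{enumerate}
\end{prop}

\begin{proof}
Fix an averaging family $\{\phi_s\}$ very close to the identity, and then take $\delta$ small. Harmonic $3$-vector fields are primitive, as $b_1(X)=0$. So every class near $[T]$ is the class of an admissible measure $\mu^T-c\mu^0+(c+\psi)\mu^\delta$, with $\psi$ small and linear in $P$.

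By Proposition~\ref{prop:dense}, there are $\delta$-Lagrangians $L^{(i)}$ whose classes form a real basis, with $[T]=\sum a_i[L^{(i)}]$ and $a_i>0$. Moreover, $\sum a_i\mu_{L^{(i)}}$ can be taken as close to $\mu^T$ as we wish. The quotient of $H_3(X,\bZ)$ by these classes is finite. By the same proposition, each of its elements is the class of a $\delta$-Lagrangian. Hence
\[
\gamma_j=[L_j']+\sum_in_{ij}[L^{(i)}],\qquad n_{ij}/N_j\to a_i,
\]
with $L_j'$ taken from a finite list. Let $L_j$ be the union of $L'_j$ and $n_{ij}$ copies $\phi_s(L^{(i)})$, with equidistributing parameters $s$. The limit $\mu$ is the average of $\sum a_i\mu_{L^{(i)}}$. This gives everything except the last equation in (c), with arbitrarily small errors in any fixed $C^k$ norm.

Let $\Psi_F$ be the symplectomorphism with small generating function $F$. The expression $(\Psi_F^*\im\Omega)(T_\mu)$ is of second order in $F$, and its integral is $T(\im\Omega)=0$. It vanishes at $(F,T_\mu)=(0,T)$, where its linearization is $F\mapsto\pm\int\tr_P\nabla^2F\,d\mu^T_x$. This operator is elliptic with no term of order zero. It is thus an isomorphism from functions modulo constants to functions of integral zero. The implicit function theorem gives a small smooth zero $F$, and we replace $L_j$ by $\Psi_F(L_j)$.
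\end{proof}

\section{Removing the phase}\label{sect:glue}

We now turn $L_j$ into a special Lagrangian. At a small scale it looks like a large number of nearly special planes. Necks at some of their intersections equalize the phase among the planes, and an ambient Hamiltonian corrects the average.

\subsection{A network of double points}

We choose parameters in the order
\[
R\gg1,\qquad t\ll1,\qquad \varepsilon\ll1,\qquad h\ll1,\qquad j\gg1,
\]
each depending on the earlier ones. The constants $c,C>0$ depend only on $X$ and $\mu^T$. A quantity is \emph{negligible} if the later choices make it arbitrarily small for fixed $R$ and $t$. It is $o(1)$ if they do so for fixed $R$.

Let $u\colon L\to X$ be the immersion $L_j$ of Proposition~\ref{prop:seed}. Rotate $\Omega$ so that $\int_L\im\Omega=0$; the angle tends to zero as $j\to\infty$. Multiply all lengths by $h^{-1}$ and put $N=h^3N_j$. In the new metric, $\mu_L/N\to\mu_x\vol_X$ as $j\to\infty$. The phase of $L$ is negligible. On balls of any radius fixed before $h$, both $X$ and $L$ are flat up to negligible errors in every $C^k$ norm.

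The \emph{cells} are the Voronoi cells $Q$ of a maximal $1$-separated subset of $X$. Two cells are adjacent if their centres are within distance $3$. The volume of $u^{-1}(Q)$ is at most $CN$. We use the following terms.
\begin{itemize}
\item A signed measure $\lambda$ on $L$ has \emph{size} $A$ if $|\lambda|$ gives mass at most $A$ to each unit ball. Its \emph{cell function} is $Q\mapsto N^{-1}\lambda(u^{-1}Q)$.
\item It is \emph{$A$-neutral} if it is a sum of measures $\lambda_i$ of total mass zero, each supported in a ball of radius $C$, with $\sum|\lambda_i|$ of size $A$.
\item A function on cells is \emph{$A$-neutral} if it is the divergence of a flow, bounded by $A$, on the adjacency graph.
\end{itemize}
Moving a measure of size $A$, or its image in $X$, by a bounded distance changes its cell function by a $CA$-neutral function.

For special planes, write $\Pi\to\Pi'$ if an element of $\SU(3)$ takes the pair to $\bR^3$ and $\operatorname{diag}(e^{i\phi_1},e^{i\phi_2},e^{i\phi_3})\bR^3$, as unoriented planes, with $\phi_k>0$ and $\sum\phi_k=\pi$. This is an open condition.

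\begin{lemma}\label{lem:network}
There is a finite set of double points $n$ of $u$, with preimages $p_n^\pm$, which has the following properties. Here $\partial_n=\delta_{p_n^+}-\delta_{p_n^-}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The points $p_n^\pm$ are $c$-separated in $L$. Up to negligible errors, their tangent planes are special planes $\Pi_n^-\to\Pi_n^+$ with all $\phi_k\ge c$.
\item The measure $\sum\partial_n$ is $C$-neutral. Identifying each pair $p_n^\pm$ makes $L$ connected.
\item Suppose that $\lambda$ has size $A$, and that its cell function is $A$-neutral up to an error at most $A'\le A$. Then there are $|q_n|\le CA$ such that $\lambda+\sum q_n\partial_n$ is $CA$-neutral up to a measure of size $CA'$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Paths of planes.} The set $\{g\in\SU(3):\bR^3\to g\bR^3\}$ is open and nonempty. As $\SU(3)$ is compact and connected, the $k$-th power of this set is the whole group for some $k\ge5$. So any two special affine planes are joined by a path $\Pi_0\to\dots\to\Pi_k$. We may prescribe the points $\Pi_0\cap\Pi_1$ and $\Pi_{k-1}\cap\Pi_k$ in $B(0,10)$. Generic translations of $\Pi_2,\dots,\Pi_{k-2}$ make the two intersection points on each intermediate plane distinct. By compactness, all intersection points can be taken in a fixed ball $B(0,C_0)$, with angles and mutual distances on each plane bounded below. These bounds persist under perturbations of a fixed small size $\kappa$.

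A \emph{disc at $x$} is a component of $u^{-1}B(x,4C_0)$ which meets $u^{-1}B(x,2C_0)$. Since $\mu^T\ge c\mu^0$, each special affine plane meeting $B(x,C_0)$ is $\kappa$-close to at least $cN$ discs at $x$.

\emph{Ports.} Let $n_0=\lceil\eta N\rceil$ for a small constant $\eta$, and then fix a large constant $D$. Take the balls of radius $D$ around a maximal $3D$-separated subset of $L$. If unit mass is spread uniformly over each ball, each cell receives at most $CN/D^3\le n_0$. By Hall's theorem, we can choose one point in each ball so that at most $n_0$ lie over each cell. We call these points \emph{ports}. Add ports on discs that contain none, until exactly $n_0$ lie over each cell. This is possible because $Cn_0<cN$. The ports are $10$-separated and $4D$-dense in $L$.

\emph{The graph.} Identify the ports with the vertices of the Cartesian product of the adjacency graph and an expander on $n_0$ vertices, of degree at most $C$ and edge expansion at least $c$ \cite{HLW06}. For each edge and each of its two directions, choose a path of planes from the disc of the first port to the disc of the second. Prescribe its first and last points within distance $1$ of the ports, so that the points near any one port are $c$-separated. Replace the intermediate planes, one at a time, by $\kappa$-close discs which contain no port and no point chosen earlier. At most $Cn_0<cN$ discs are excluded at each step. The intersections of consecutive discs are our double points.

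Property (a) and connectedness hold by construction. Each intermediate disc carries one point $p^+$ and one point $p^-$. So does the neighbourhood of a port, for each edge at that port. This proves (b).

For (c), move $\lambda$ to the nearest ports. Distribute the flow between two adjacent cells equally among the $n_0$ edges joining them, and distribute the error equally among the ports of its cell. What remains is bounded by $CA$ and has sum zero over each cell. By the max-flow min-cut theorem, it is the divergence of a flow bounded by $CA$ on the expander. Finally, for an edge $p\to p'$, the measure $\delta_{p'}-\delta_p$ equals the sum of the $\partial_n$ along its path, up to dipoles of bounded length. Each dipole is used a bounded number of times.
\end{proof}

\subsection{Inserting the necks}

For $\Pi^-\to\Pi^+$ there is a \emph{Lawlor neck} $\Lambda\subset\bC^3$, an embedded special Lagrangian $S^2\times\bR$ asymptotic to $\Pi^-\cup\Pi^+$; see \cite{Law89} and \cite[Example~6.11]{Joy03}. After a dilation, its ends are the graphs over $\Pi^\pm$ of the differentials of functions $\mp1/(4\pi r)+O(r^{-2})$, with corresponding bounds on derivatives.

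At each double point $n$, choose a Darboux chart which takes the two discs exactly to $\Pi_n^\pm$, and in which the metric and $\Omega$ are standard up to negligible errors. Replace the planes by $t\Lambda$, cutting off the two potentials between radii $r_1$ and $2r_1$. Here $r_1$ is a constant, and $100r_1$ is less than the separation in Lemma~\ref{lem:network}. We get a connected Lagrangian immersion $u_0\colon M\to X$. It satisfies
\begin{equation}\label{eq:Z}
u_0(M)-u(L)=\sum_n\partial Z_n,
\end{equation}
where $Z_n$ is a $4$-chain of mass at most $Ct^3$ in a unit ball. Let $\pi\colon M\to L$ be the graph projection on the ends, extended by sending the core of each neck to $p_n^-$. On the ends, the metrics of $M$ and $L$ differ by $O((t/r)^6)$ and negligible terms. Extend $r$ to a function on $M$ which is comparable to $t$ on the cores and to $1$ away from the necks.

We use two weights,
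\[
w=t^3+(t/r)^{7/2},\qquad \nu=(t/r)^{5/2}.
\]
They satisfy $\nu^2\le Cw$ and $\nu/r\le Cw/t$, and the integral of $w$ over a unit ball is at most $Ct^3$. All H\"older norms are the scale-invariant ones on balls of radius $cr$. For a function $e$, let $\|e\|$ be the supremum of its local $C^{0,1/2}$ norms divided by $w$. For a $1$-form $b$, let $\|b\|$ be the supremum of its local $C^{1,1/2}$ norms divided by $r\nu$. We write $\Delta=d^*d$.

The construction of Weinstein neighbourhoods is local and commutes with scaling. So closed $1$-forms with $\|a\|\le c$ define Lagrangian immersions $u_a$. We fix signs so that $\iota_{\dot u}\omega$ pulls back to $b$ along $s\mapsto u_{a+sb}$. The function
\[
\Theta(a)=u_a^*\im\Omega/\vol_M
\]
depends smoothly on $a/r$ and $\nabla a$ at each point, with uniform bounds. Its linearization at $0$ is $b\mapsto d^*(\cos\theta\,b)$, and $\theta=O(t^3)$ on $M$. Since $\nu^2\le Cw$,
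\begin{equation}\label{eq:quad}
\|\Theta(a+b)-\Theta(a)-d^*b\|\le C\bigl(\|a\|+\|b\|+o(1)\bigr)\|b\|.
\end{equation}

The diameter of $X$ is of order $h^{-1}$, so we also need to control errors at large scales. For $\psi\in C^2(X)$ put $\tn=\sum_Q\sup_Q|\nabla^2\psi|$. Let $\fm_a(e)$ be the least constant such that
\[
\Bigl|\int_M(\psi\circ u_a)\,e\Bigr|\le\fm_a(e)\,t^3N\tn\quad\text{for all }\psi,
\]
and set $\|e\|_a=\|e\|+R^{-4}\fm_a(e)$.

Let $X_\psi$ be the vector field with $\iota_{X_\psi}\omega=d\psi$, and put $\eta_\psi=\iota_{X_\psi}\im\Omega$. Since $\omega\wedge\im\Omega=0$ and both forms are parallel,
\[
d(\psi\im\Omega)=-\omega\wedge\eta_\psi,\qquad |d\eta_\psi|\le C|\nabla^2\psi|.
\]
For closed $b$ define $I_a(b,\psi)=-\int_Mb\wedge u_a^*\eta_\psi$. By Cartan's formula, this is the derivative of $\int u_{a+sb}^*(\psi\im\Omega)$ at $s=0$.

\begin{lemma}\label{lem:moment}
Let $b$ be closed.
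\begin{enumerate}[label=\textup{(\alph*)}]
\item $|I_{a'}(b,\psi)-I_a(b,\psi)|\le CN\tn\sup\int|b||a'-a|$, where the supremum is over unit balls of $M$. In particular,
\[
\Bigl|\int u_{a+b}^*(\psi\im\Omega)-\int u_a^*(\psi\im\Omega)-I_a(b,\psi)\Bigr|\le C\|b\|^2t^3N\tn .
\]
\item If $u_a$ maps the support of $b$ into a nearly flat ball $O$ of radius $\varrho$, then $|I_a(b,\psi)|\le C\varrho\|b\|_{L^1}\sup_O|\nabla^2\psi|$.
\item $\fm_0(\Theta(0))\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $b$ is closed, the derivative of $I_a(b,\psi)$ in $a$ is $-\int b\wedge u_a^*\iota_{\dot u}d\eta_\psi$. Also, $(r\nu)^2$ has integral at most $Ct^3$ over a unit ball. This gives (a). On $O$, the Poincar\'e lemma gives $\eta_\psi=d\xi+\zeta$ with $|\zeta|\le C\varrho\sup_O|\nabla^2\psi|$. The term $d\xi$ does not contribute, which gives (b).

In the same way, since $\partial Z_n$ is Lagrangian, $\int_{\partial Z_n}\psi\im\Omega=-\int_{Z_n}\omega\wedge\zeta$. The sum of these terms is at most $Ct^3N\tn$. For fixed $h$, the set $\{\tn\le1\}$ is precompact in $C^1$ modulo constants. Constants do not contribute, so $N^{-1}\int_L\psi\im\Omega\to0$ uniformly on this set by Proposition~\ref{prop:seed}(c). Now (c) follows from \eqref{eq:Z}.
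\end{proof}

\subsection{The linear problem}

We need one fact about the neck $\Lambda$. Suppose that $e=O(r^{-7/2})$ in $C^{0,1/2}$ and $\int_\Lambda e=0$. Then $e=\Delta v$, where $v$ is a constant plus $O(r^{-3/2})$ in $C^{2,1/2}$ on each end. Indeed, by the Fredholm theory of \cite{LM85,Mar02}, the obstructions to a solution of order $r^{-3/2}$ are the harmonic functions of order $r^{1/2}$. These are spanned by $1$ and a function with different limits at the two ends. The second obstruction is removed by allowing different constants at the ends. The bounds are uniform for $\phi_k\ge c$.

\begin{lemma}\label{lem:local}
Let $\|e\|\le A$ and $|q_n|\le At^3$. Suppose that $\pi_*(e\,\vol_M)+\sum q_n\partial_n$ is $At^3$-neutral up to a measure of size $At^3/R$. Then there is a closed $1$-form $b$ with
\[
\|b\|\le CA,\qquad\|e+d^*b\|\le CA/R,\qquad|I_a(b,\psi)|\le CR^2At^3N\tn .
\]
If all $q_n=0$ and $e$ is supported in $\{r\ge r_1\}$, then $\|b\|=o(1)A$.
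\end{lemma}

\begin{proof}
Take $A=1$. Cutting off at $r\sim t^{1/7}$ gives $e=e'+\sum e_n$, with $e'=O(t^3)$ and with $e_n=O((t/r)^{7/2})$ supported near the neck $n$. Let $c_n^\pm$ be the mass of $\pi_*(e_n\vol_M)+q_n\partial_n$ near $p_n^\pm$. Then $c_n^\pm=O(t^3)$ and $c_n^++c_n^-=\int e_n$. The measure
\[
\lambda=e'\vol_L+\sum c_n^\pm\delta_{p_n^\pm}
\]
is $Ct^3$-neutral up to size $Ct^3/R$.

Let $d$ be the distance in $L$, and let $f$ be the convolution of $-\lambda$ with $\chi(d/R)/(4\pi d)$. Up to negligible terms on $\{r\ge ct\}$, we have $\Delta f=-\lambda+k_R*\lambda$. The smooth kernel $k_R$ is supported in $\{d\le2R\}$ and satisfies $|\nabla^ik_R|\le CR^{-3-i}$. By neutrality, $k_R*\lambda=O(t^3/R)$ in $C^1$. Near $p_n^\pm$,
\[
f=-\frac{c_n^\pm}{4\pi r}+f_n^\pm ,
\]
and Schauder estimates bound $df_n^\pm$ by $C_Rt^3$ in the local $C^{1,1/2}$ norms, with $C_R$ depending on $R$.

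Let $\chi_n^\pm$ be a cutoff at $r\sim t$, equal to $1$ on the corresponding end and to $0$ on the rest of the neck. Put $b_1=df$ away from the necks, and $b_1=\sum_\pm d\bigl(\chi_n^\pm(f-f_n^\pm(p_n^\pm))\bigr)$ on the neck $n$. This form is closed. The poles contribute at most $C$ to $\|b_1\|$, and the other terms contribute $o(1)$. Cutting off $f_n^\pm$ and changing the metric cause errors of norm $o(1)$. So $e+d^*b_1$ has norm at most $C/R$, apart from the terms
\[
\bar e_n=e_n-\sum_\pm c_n^\pm\,\Delta_{t\Lambda}\Bigl(\frac{\chi_n^\pm}{4\pi r}\Bigr)
\]
on the necks. On $t\Lambda$ we have $\bar e_n=O((t/r)^{7/2})$ and $\int\bar e_n=\int e_n-c_n^+-c_n^-=0$. Solve $\Delta v_n=-\bar e_n$ as above, and cut off the decaying part of $v_n$ at $r\sim r_1$. The differential is a closed form $b_n'$, supported on the neck, with $\|b'_n\|\le C$. The cutoff error is $O(t^{7/2})=o(t^3)$. So $b=b_1+\sum b_n'$ satisfies the first two bounds. In the last case of the lemma there are no poles and no $b_n'$.

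For the third bound, split $f$ by a partition of unity at unit scale on $L$, constant on the discs $\{r\le2r_1\}$. This writes $b$ as a sum of closed forms with supports of bounded diameter, at most $CN$ of them over each cell. Each has $L^1$ norm at most $CR^2t^3$. Apply Lemma~\ref{lem:moment}(b).
\end{proof}

\begin{lemma}\label{lem:global}
Let $\|a\|\le c$ and $\|e\|_a\le A$. Then there is a closed $1$-form $b$ with
\[
\|b\|\le CA\log R,\qquad\|e+d^*b\|\le CA\frac{\log R}R,\qquad
\Bigl|\int(\psi\circ u_a)e+I_a(b,\psi)\Bigr|\le CR^3At^3N\tn .
\]
\end{lemma}

\begin{proof}
Take $A=1$. Let $\bar\psi(x)$ be the average of $\psi\circ\exp_x$ against a radial bump function on the unit ball. Then $|\bar\psi-\psi|(x)\le C\sup_{B(x,1)}|\nabla^2\psi|$. Define a function $g$ on $X$ by $\int g\psi=N^{-1}\int(\bar\psi\circ u_a)e$. It has integral zero, its derivatives are $O(t^3)$, and
\begin{equation}\label{eq:g}
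\Bigl|N\int g\psi-\int(\psi\circ u_a)e\Bigr|\le Ct^3N\tn,\qquad\Bigl|\int g\psi\Bigr|\le CR^4t^3\tn .
\end{equation}

Define $\cL$ by $\int\psi\,\cL F=-T_\mu(dF\wedge\eta_\psi)$, using the unrotated $\Omega$. On a special plane $P$ we have $-(dF\wedge\eta_\psi)(P)=\langle\nabla_PF,\nabla_P\psi\rangle$. Hence $\cL$ is uniformly elliptic, in divergence form, and equal to $-\int\tr_P\nabla^2F\,d\mu_x$ up to negligible coefficients. Its Green function satisfies
\[
|\nabla_x^k\nabla_y^l\Gamma(x,y)|\le C\operatorname{dist}(x,y)^{-4-k-l}\qquad(k\le4,\ l\le2).
\]
These bounds hold before rescaling by Proposition~\ref{prop:seed}(c), and they are scale invariant.

Solve $\cL F=-g$. To estimate $\nabla^kF(x)$, cut $g$ smoothly at distances $10$ and $R^4$ from $x$. The inner part contributes $O(t^3)$ by local regularity. The middle part contributes at most $Ct^3\int_1^{2R^4}s^{1-k}ds$. By \eqref{eq:g}, the outer part contributes at most $CR^4t^3\int_{R^4}^\infty s^{-1-k}ds\le Ct^3$. Thus
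\[
|\nabla F|\le CR^4t^3,\qquad|\nabla^kF|\le Ct^3\log R\quad(k=2,3,4).
\]

Put $b_0=d(F\circ u_0)$, so that $\|b_0\|=o(1)$. The mean curvature of $M$ is $O(t^3)$. Therefore $d^*b_0=-\tr_{TM}\nabla^2F+o(t^3)$, and $\|d^*b_0\|\le C\log R$. Since $\mu_L/N\to\mu_x\vol_X$ and $\nabla^2F$ is uniformly Lipschitz, the cell function of $\pi_*(d^*b_0\,\vol_M)$ is $-\int_Qg+o(t^3)$. The cell function of $\pi_*(e\,\vol_M)$ differs from $\int_Qg$ by a $Ct^3$-neutral function. So Lemma~\ref{lem:network}(c) and Lemma~\ref{lem:local} apply to $e+d^*b_0$, with $A=C\log R$ in the latter. They give a form $b'$, and $b=b_0+b'$ satisfies the first two bounds.

It remains to estimate $I_a(b_0,\psi)$. Replace $a$ by $0$ using Lemma~\ref{lem:moment}(a). Replace $M$ by $L$ using \eqref{eq:Z} and Stokes' theorem. Then replace $L$ by $NT_\mu$, using that the forms $dF\wedge\eta_\psi$ with $\tn\le1$ are bounded in $C^1$ for fixed $h$. Each step costs $o(1)t^3N\tn$, and the result is $N\int\psi\,\cL F=-N\int g\psi$. The third bound follows from \eqref{eq:g} and the bound on $I_a(b',\psi)$.
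\end{proof}

\subsection{Immersed and embedded solutions}

\begin{prop}\label{prop:immersed}
There is a smooth closed $1$-form $a$ with $\|a\|\le R^{-1/2}$ and $\Theta(a)=0$.
\end{prop}

\begin{proof}
Up to an error of norm $o(1)$, the function $\Theta(0)$ is supported on the cutoff annuli. There it equals $\mp t^3\Delta(\chi(r/r_1)/4\pi r)$, which has integral $\pm t^3$ near $p_n^\pm$. By Lemma~\ref{lem:network}(b), the last case of Lemma~\ref{lem:local} applies with $A=C$. It gives $a_1$ with $\|a_1\|=o(1)$. By \eqref{eq:quad} and Lemma~\ref{lem:moment}, we have $\|\Theta(a_1)\|\le C/R$ and $\fm_{a_1}(\Theta(a_1))\le CR^2$.

Put $A_k=\|\Theta(a_k)\|_{a_k}$, so that $A_1\le C/R$. Suppose that $A_k\le A_1$ and $\|a_k\|\le R^{-1/2}$. Apply Lemma~\ref{lem:global} to $\Theta(a_k)$, and set $a_{k+1}=a_k+b$. Then \eqref{eq:quad} and Lemma~\ref{lem:moment}(a) give
\[
A_{k+1}\le CR^{-1/2}(\log R)A_k\le\tfrac12A_k .
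\]
Moreover, $\|a_{k+1}\|\le o(1)+CR^{-1}\log R\le R^{-1/2}$. So the iteration continues and converges. The local potentials of the limit are $C^{2,1/2}$ solutions of a smooth elliptic equation, and hence are smooth.
\end{proof}

Let $\mathsf D$ be the linearization of $\Theta$ at this solution, acting on closed forms. By McLean's theorem \cite{McL98}, its kernel is the tangent space of a smooth family of special Lagrangian immersions through $u_a$.

\begin{lemma}\label{lem:separate}
If $x_1,\dots,x_k\in M$, with $k\le3$, are distinct points with the same image under $u_a$, then the evaluation map $\ker\mathsf D\to\bigoplus T_{x_i}^*M$ is surjective.
\end{lemma}

\begin{proof}
By \eqref{eq:quad}, $\|\mathsf Db-d^*b\|\le CR^{-1/2}\|b\|$. Since $\Theta(a)=0$, we also have $\int(\psi\circ u_a)\mathsf Db=I_a(b,\psi)$. Iterating Lemma~\ref{lem:global} therefore solves $\mathsf Db'=e$, with
\begin{equation}\label{eq:inverse}
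\sup|b'|\le Ct\|b'\|\le Ct(\log R)\|e\|_a .
\end{equation}

Given $y\in L$ and a unit covector at $y$, extend the covector to a linear function in normal coordinates, and cut this off at radius $t^{-3}$. The resulting function $f$ has bounded gradient, and its higher derivatives are $O(t^3)$. Keeping these bounds, make $f$ affine on each disc $\{r\le3r_1\}$. As $\bC^3=\Pi_n^-\oplus\Pi_n^+$, a unique constant $1$-form on $\bC^3$ restricts to $df$ on both discs at $n$. Restricting it to the neck extends $df$ to a closed form $b$ on $M$.

This form is bounded in the local $C^{1,1/2}$ norms, and $\|d^*b\|\le C$. As $\nu/r\le Cw/t$, we get $\|\mathsf Db\|\le CR^{-1/2}/t$. Its $L^1$ norm is bounded independently of $N$, so $\fm_a(\mathsf Db)$ is negligible by Lemma~\ref{lem:moment}(b). By \eqref{eq:inverse}, $b$ is uniformly within $CR^{-1/2}\log R$ of an element of $\ker\mathsf D$.

The \emph{feet} of $x_i$ are $p_n^\pm$ if $x_i$ lies in the region $\{r\le2r_1\}$ of the neck $n$. Otherwise its only foot is $\pi(x_i)$. Suppose that feet of two different $x_i$ were within distance $10t^{-3}$ in $L$. Since $L$ is nearly flat at that scale, they would be within $5r_1$. The two points would then lie on one small disc, or on one neck together with its two discs. This is impossible, because $u_a$ is injective on such a piece. Likewise, the two feet of one neck are far apart in $L$.

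Hence bounded combinations of the forms $b$ centred at the feet of $x_i$ take any unit value at $x_i$ and vanish at the other points. For large $R$, surjectivity survives the correction.
\end{proof}

\begin{thm}\label{thm:ample}
Let $T$ be ample, and let $\gamma_j\in H_3(X,\bZ)$ and $N_j\to\infty$ satisfy $\gamma_j/N_j\to[T]$. For large $j$, the class $\gamma_j$ contains a connected embedded special Lagrangian $S_j$. These can be chosen so that $S_j/N_j\to T$ as currents.
\end{thm}

\begin{proof}
Proposition~\ref{prop:immersed} gives a connected special Lagrangian immersion in $\gamma_j$. By Lemma~\ref{lem:separate} and Sard's theorem, a generic nearby member of McLean's family has only transverse double points and no triple points. We now use \cite[Theorem~9.7]{Joy03}; see also \cite{Lee03}. It states that a compact connected immersed special Lagrangian $3$-fold, whose self-intersections are transverse double points, is a limit of embedded special Lagrangians obtained by inserting necks at those points. These are connected and have the same class.

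The difference $u_a(M)-u(L)$ bounds a chain of mass at most $CN$ per cell. In the original metric, its total mass is at most $ChN_j$. Moreover, $L_j/N_j$ converges to a current within $\varepsilon$ of $T$. Since $\varepsilon$ and $h$ can be arbitrarily small, a diagonal choice gives $S_j/N_j\to T$.
\end{proof}

\section{The criterion for special Lagrangian classes}\label{sect:main}

Theorem~\ref{thm:reg} passes from calibrated currents to ample ones, and Theorem~\ref{thm:ample} passes from ample currents to submanifolds. We now combine them.

\begin{thm}\label{thm:cone}
Let $X$ be a compact simply connected Calabi--Yau threefold.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The set $\cC_X^\circ$ consists of the classes of currents that are ample for some $e^{-i\vartheta}\Omega$. It is nonempty and dense in $\cC_X$.
\item If $\cC'\subset\cC_X^\circ\cup\{0\}$ is a closed cone, then all but finitely many $\gamma\in H_3(X,\bZ)$ with real class in $\cC'$ contain a connected embedded special Lagrangian.
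\end{enumerate}
In particular, $\cC_X$ is the closure of the union of the rays spanned by classes of connected embedded special Lagrangians.
\end{thm}

\begin{proof}
Let $T$ be ample. If $[T]$ were not an interior point of the closed cone $\cC_X$, it would be a limit of classes $\gamma_j/N_j\notin\cC_X$, with $\gamma_j$ integral and $N_j\to\infty$. This contradicts Theorem~\ref{thm:ample}. So ample classes, among them $[T_0]$, lie in $\cC_X^\circ$. They are dense in $\cC_X$ by Corollary~\ref{cor:big}.

Conversely, let $\gamma\in\cC_X^\circ$, and rotate $\Omega$ so that $Z(\gamma)>0$. For small $\varepsilon>0$, the class $\gamma-\varepsilon[T_0]$ lies in $\cC_X$ and has positive period. It therefore contains a calibrated current. By Corollary~\ref{cor:big}, $\gamma$ contains an ample current. This proves (1).

If (2) failed, there would be distinct classes $\gamma_j$ in $\cC'$ with no such representative. The torsion subgroup is finite, so $N_j=\|\gamma_j\|\to\infty$. A subsequence of $\gamma_j/N_j$ converges to a point of $\cC_X^\circ$. By (1), this contradicts Theorem~\ref{thm:ample}.
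\end{proof}

\begin{thm}\label{thm:approx}
Every closed real current calibrated by $\re\Omega$ is a weak limit of positive multiples of connected embedded special Lagrangians whose phases tend to zero.
\end{thm}

\begin{proof}
Approximate the current by the ample currents $T^\rho$ of Theorem~\ref{thm:reg}. For each $\rho$, choose rational classes $\gamma_j/N_j\to[T^\rho]$ with $N_j\to\infty$, and apply Theorem~\ref{thm:ample}. The phases $\arg Z(\gamma_j)$ tend to zero. All masses are bounded by the periods, so a diagonal sequence converges.
\end{proof}

The last step is the one that \cite[Lemma~3.5]{LLS20} takes on a K3 surface, with a vector of positive square in place of a point of $\cC_X^\circ$.

\begin{cor}\label{cor:decomp}
Every class in $H_3(X,\bZ)$ is a sum of two classes of connected embedded special Lagrangians. If $X$ is rigid, then all but finitely many classes contain a connected embedded special Lagrangian.
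\end{cor}

\begin{proof}
Choose an integral class $\gamma'\in\cC_X^\circ$, and write $\gamma=(\gamma+k\gamma')+(-k\gamma')$. Since $\cC_X=-\cC_X$, Theorem~\ref{thm:cone}(2) applies to both terms for large $k$.

If $h^{2,1}(X)=0$, every nonzero real class is a positive multiple of the class of $T_0$ for one of the forms $e^{-i\vartheta}\Omega$. So we may take $\cC'=H_3(X,\bR)$ in Theorem~\ref{thm:cone}(2).
\end{proof}

\end{document}
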